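# The Calderón problem for isotropic elasticity on smooth Riemannian manifolds, with data on one boundary patch

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that static displacement and traction measurements on any open boundary patch determine a compact manifold of dimension $n\ge3$, its Riemannian metric and both Lamé coefficients, up to an isometry fixing the patch. The coefficients are only assumed smooth and strongly convex.

## 1. Introduction

An *elastic structure* on an $n$-manifold is a triple $\mathfrak s=(g,\lambda,\mu)$ consisting of a smooth Riemannian metric and smooth functions with
$$\mu>0,\qquad n\lambda+2\mu>0 .$$
Write $\mathcal L$ for the Lie derivative and $e(u)=\frac12\mathcal L_ug$ for the strain of a vector field $u$. The energy is
$$E(u,v)=\int\big(\lambda\operatorname{div}u\operatorname{div}v+2\mu\langle e(u),e(v)\rangle\big)\,dV_g .$$
In coordinates, the Lamé operator $L$ is defined by $E(u,v)=\int Lu\cdot v\,dx$ for test fields $v$. It is symmetric for Lebesgue measure.

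Let $M$ be compact and connected with smooth boundary, and let $\Gamma\subset\partial M$ be open and nonempty. The unit normal identifies $TM|_\Gamma$ with $T\Gamma\oplus\mathbb R$. For $f\in C_c^\infty(\Gamma;T\Gamma\oplus\mathbb R)$, extended by zero, Korn's inequality gives a unique solution $u_f$ of $Lu=0$, $u|_{\partial M}=f$. The local elastic Dirichlet-to-Neumann map is the form
$$\Lambda^\Gamma_{\mathfrak s}(f,f')=E(u_f,u_{f'})=\int_\Gamma\big\langle\lambda(\operatorname{div}u_f)\nu+2\mu\, e(u_f)\nu,\ f'\big\rangle\,dS_g .$$

**Theorem 1.** *Let $M_1,M_2$ be compact connected manifolds of dimension $n\ge3$ whose smooth boundaries have a nonempty open subset $\Gamma$ in common. Let $\mathfrak s_j$ be an elastic structure on $M_j$. If $\Lambda^\Gamma_{\mathfrak s_1}=\Lambda^\Gamma_{\mathfrak s_2}$, there is a diffeomorphism $\Phi:M_1\to M_2$ with*
$$\Phi|_\Gamma=\mathrm{id},\qquad g_1=\Phi^*g_2,\qquad\lambda_1=\lambda_2\circ\Phi,\qquad\mu_1=\mu_2\circ\Phi .$$

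Conversely, every such $\Phi$ preserves the data. An isometry of a connected manifold that fixes $\Gamma$ pointwise is the identity, so we obtain the following.

**Corollary 2.** *On any compact connected smooth Riemannian manifold with boundary of dimension $n\ge3$, and in particular on any bounded smooth domain in $\mathbb R^3$, the map $\Lambda^\Gamma$ on any nonempty open $\Gamma$ determines $\lambda$ and $\mu$ everywhere.*

The condition $n\lambda+2\mu>0$ in Theorem 1 cannot be relaxed to $n\lambda+2\mu\ge0$. If $n\lambda+2\mu\equiv0$, the energy is invariant under $(g,\lambda,\mu)\mapsto(e^{2\phi}g,e^{-n\phi}\lambda,e^{-n\phi}\mu)$. We do not treat $n=2$.

### Previous results

*Euclidean domains, full data.* Nakamura–Uhlmann [NU] and Eskin–Ralston [ER] proved uniqueness in $\mathbb R^3$ for small $\nabla\mu$. Imanuvilov–Yamamoto [IY] settled the planar case. In 2026, OpenAI [O1] and Diao–Durdiev [DD] independently removed the smallness condition in $\mathbb R^3$.

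*Partial data.* Imanuvilov–Uhlmann–Yamamoto [IUY] treated constant $\mu$ in $\mathbb R^3$. Beretta–Francini–Vessella [BFV] treated piecewise constant coefficients on a known partition.

*Elasticity on manifolds.* For a known metric, Tan–Liu [TL] determined the boundary jets of $\lambda,\mu$, and proved global uniqueness in the real-analytic case. For known Lamé coefficients, Tan [T] determined the boundary jet of the metric. Liu [Li] determined real-analytic metrics when $\lambda,\mu$ are constants.

*Laplace operators.* The analytic anisotropic Calderón problem was solved in [LU, LTU]. OpenAI recently solved the smooth one-patch problem for the Laplace–Beltrami operator [O2] and for unitary connections of rank two [O3]. Those operators have scalar principal symbol, which $L$ does not.

Theorem 1 removes three restrictions of [O1, DD] at once: full data, dimension three, and known flat geometry. To my knowledge, Corollary 2 is new already for a patch on a ball in $\mathbb R^3$, and for full data on a general smooth manifold.

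### Method

The outline is that of [O2]. One attaches a cap, continues a mixed Green kernel towards the diagonal under a temporary bound on the difference of the coefficients, improves that bound, and globalizes as in [LU, LTU, LLS]. No theorem of [O1–O3] is used. There are three new ingredients.

1. We shrink distance tubes of a *negatively curved* conformal metric. Their boundaries are characteristic for an ultrahyperbolic equation satisfied by the kernel, and convexity of the distance gives an energy estimate. This replaces the spherical harmonic analysis of [O2] and applies to systems (§§6–7).
2. The operators that intertwine two Lamé systems satisfy, after linearization, an overdetermined system of finite type. This replaces harmonic coordinates (§4).
3. We determine the boundary jets of $g,\lambda,\mu$ simultaneously (§3).

## 2. Preliminaries

**Reduction to a Laplace system.** Following [AITY], put $Ju=(u,a\operatorname{div}u)$, where $0<a\le1$. We take $a=1$ until §7. In coordinates, with $\Delta_g$ acting componentwise,
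$$\Delta_g Ju=a^{-1}\mathcal P(Ju)+\mathcal P'(Lu),\tag{1}$$
where $\mathcal P,\mathcal P'$ are first-order operators with coefficients bounded uniformly in $a$.

Indeed, the Lamé equation expresses $\mu\Delta_gu$ through $Lu$ and derivatives of $(u,\operatorname{div}u)$ of order at most one. Its divergence expresses $(\lambda+2\mu)\Delta_g\operatorname{div}u+2\langle\nabla\mu,\Delta_gu\rangle$ through the same quantities and $\nabla Lu$. Substitute the first identity into the second.

**Carleman estimates.** Call $\varphi$ *admissible* for $g$ at a point if $d\varphi\neq0$ and $\operatorname{Hess}\varphi$ has positive trace on every two-plane containing $\nabla\varphi$. This condition is conformally invariant. On a relatively compact region on whose closure $\varphi$ is admissible, Hörmander's estimate [H, §8.3] states that
$$\tau^3\|e^{\tau\varphi}v\|^2+\tau\|e^{\tau\varphi}\nabla v\|^2\le C\|e^{\tau\varphi}\Delta_gv\|^2$$
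for test functions $v$ and large $\tau$. By (1), test fields satisfy
$$\|e^{\tau\varphi}u\|^2\le C\big(\|e^{\tau\varphi}Lu\|^2+\|e^{\tau\varphi}\nabla Lu\|^2\big).\tag{2}$$

In particular, $L$ has unique continuation from open sets. On a ball of radius $R$ where $|g-I|+R|\partial g|$ is small, the weight $|x-z|^{-2}$ is admissible. The usual cutoff argument then gives, for solutions on concentric balls of radii $r_1<r_2<r_3$,
$$\|u\|_{L^2(r_2)}\le C\|u\|_{L^2(r_1)}^{\vartheta}\|u\|_{L^2(r_3)}^{1-\vartheta},\qquad 0<\vartheta<\frac{r_2^{-2}-r_3^{-2}}{r_1^{-2}-r_3^{-2}}.\tag{3}$$

**Green kernels.** The Dirichlet inverse $G$ of $L$ is pseudodifferential of order $-2$ in the interior. Its kernel satisfies $G(x,y)^T=G(y,x)$ and, locally, $|\partial_{x,y}^\alpha G|\le C_\alpha|x-y|^{2-n-|\alpha|}$.

**First variation.** Let $\dot L_q$ be the derivative of $L$ in the direction $q=(h,\dot\lambda,\dot\mu)$. Diffeomorphism invariance gives
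$$L\mathcal L_X+\dot L_{\mathcal L_X\mathfrak s}=\mathcal L_XL,\tag{4}$$
where the last $\mathcal L_X$ acts on covector densities.

Suppose that $g=I$ and that $\lambda,\mu$ are constant. Put $h_0=\frac12\operatorname{tr}h$, $\hat\lambda=\dot\lambda+\lambda h_0$ and $\hat\mu=\dot\mu+\mu h_0$. The variation of the energy density is
$$\begin{aligned}\mathcal B_q(u,v)={}&\hat\lambda\operatorname{div}u\operatorname{div}v+2\hat\mu\,e(u):e(v)+\lambda\nabla h_0\cdot(u\operatorname{div}v+v\operatorname{div}u)\\&+\mu\big[\mathcal L_uh:e(v)+\mathcal L_vh:e(u)-4\operatorname{tr}(h\,e(u)e(v))\big].\end{aligned}\tag{5}$$
If $h=2\phi I$ and $\beta=(n\lambda+2\mu)\phi$, this becomes
$$\mathcal B_q(u,v)=\hat\lambda\operatorname{div}u\operatorname{div}v+2\hat\mu\,e(u):e(v)+\nabla\beta\cdot(u\operatorname{div}v+v\operatorname{div}u).\tag{6}$$

## 3. Reduction to a local theorem

Sections 4–8 prove the following statement.

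**Theorem 3.** *Use normal coordinates to identify small interior geodesic balls in two compact elastic manifolds of dimension $n\geq3$ with $V=\{|x|<R\}$. Let $U=\{|x|<R_0\}$, where $0<R_0<R$. If $\mathfrak s_1=\mathfrak s_2$ on $U$ and $G_1=G_2$ on $U\times U$, then $\mathfrak s_1=\mathfrak s_2$ near $\overline U$.*

Here "small" means that the metrics are close enough to $I$ for (3) to hold in $V$. We first deduce Theorem 1.

**Lemma 4.** *Under the hypotheses of Theorem 1, the structures have the same Taylor series on $\Gamma$ in their boundary normal coordinates.*

*Proof.* Let $g'$ be the boundary metric and put $\varkappa=(\lambda+\mu)/(\lambda+3\mu)$. By [TL, Theorem 1.1], the tangential and normal diagonal blocks of the principal symbol of the form $\Lambda^\Gamma$ are
$$\mu\sqrt{\det g'}\,\Big(|\xi|g'+\varkappa\frac{\xi\otimes\xi}{|\xi|}\Big),\qquad\mu\sqrt{\det g'}\,(1+\varkappa)|\xi| .$$
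The normal block gives $g_2'=c^2g_1'$ for a positive function $c$. Restricting the tangential block to $\ker\xi\ne0$ gives $c^n\mu_2=\mu_1$, and the rest of that block gives $\varkappa_1=\varkappa_2$. The normal block now gives $c^{n-2}\mu_2=\mu_1$. Thus $c=1$, and the structures agree on $\Gamma$.

Suppose inductively that $\mathfrak s_2-\mathfrak s_1=x_n^kq(x')+O(x_n^{k+1})$, with $k\ge1$ and $q=(h,\dot\lambda,\dot\mu)$. Take boundary data $e^{iN\omega\cdot x'}f(x')$ supported in a chart. The solutions have the standard boundary layer expansions
$$e^{iN\omega\cdot x'}\sum_{l\ge0}N^{-l}w_l(x',Nx_n).$$
The profiles decay exponentially and are found successively from the half-line Dirichlet problem with coefficients frozen at $(x',0)$. Coercivity makes the remainder smaller in $H^1$ than any prescribed power of $N^{-1}$.

Insert truncated expansions $u^{(1)},v^{(2)}$ for the two structures into $(E_2-E_1)(u^{(1)},\overline{v^{(2)}})$. Equality of the data makes this negligible. Its coefficient of $N^{1-k}$ must therefore vanish. Localizing in $x'$, we get
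$$\int_0^\infty\mathcal B_{x_n^kq}(u,\bar v)\,dx_n=0\tag{7}$$
for all decaying solutions $u,v$ of the frozen system with tangential frequency $\omega$. Here $q$ is also frozen, and we may assume $g=I$. Note that $he_n=0$.

Let $\omega,\omega'$ be orthonormal tangential vectors, and let $\zeta=i\omega-e_n$. For $u=v=\omega'e^{\zeta\cdot x}$, (5) and (7) give
$$2\hat\mu+\mu\big(2h(\omega',\omega')-h(\omega,\omega)\big)=0 .$$
Interchanging $\omega$ and $\omega'$ shows that $h=2\phi(I-e_n\otimes e_n)$ for a constant $\phi$.

The field $X=\phi x_n^{k+1}e_n/(k+1)$ has $\mathcal L_Xg=2\phi x_n^ke_n\otimes e_n$. This variation satisfies (7) by diffeomorphism invariance, since $X$, $\mathcal L_Xu$ and $\mathcal L_Xv$ vanish at $x_n=0$. Adding it, we may assume $h=2\phi I$ and use (6).

Consider the solutions
$$u'=\zeta e^{\zeta\cdot x},\qquad u''=\big((\lambda+3\mu)e_n-(\lambda+\mu)x_n\zeta\big)e^{\zeta\cdot x}.$$
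They have $\operatorname{div}u'=0$ and $\operatorname{div}u''=-2\mu e^{\zeta\cdot x}$. The pairs $(u',u')$, $(u',u'')$, $(u'',u'')$ in (7) give successively $\hat\mu=0$, $\beta=0$, $\hat\lambda=0$. Hence $\phi=0$ and $q=0$. ∎

*Proof of Theorem 1 from Theorem 3.* Attach to both manifolds a cap $O=\{-b(x')<x_n<0\}$, where $b\ge0$ is a small bump function supported in $\Gamma$ and $\{b>0\}$ is connected and nonempty. By Lemma 4, the structures extend smoothly to the enlarged manifolds $\tilde M_j$ so that they agree on $O$.

The Green kernels agree on $O\times O$. To see this, take a source $f$ in $O$, and replace $G_1f|_{M_1}$ by the solution on $M_2$ with the same boundary value. That value is supported in $\Gamma$, so the tractions on $\Gamma$ agree. The glued field is therefore $G_2f$.

Fix a ball $O'\Subset O$. For $f\in C_c^\infty(O')$, set $\mathrm{ev}^j_x(f)=G_jf(x)$. If $x\ne x'$ are interior points, then $(\mathrm{ev}^j_x,\mathrm{ev}^j_{x'})$ is surjective. Otherwise a nonzero combination $w$ of point masses at $x,x'$ would have $G_jw=0$ on $O'$. By unique continuation, $G_jw$ would be supported in $\{x,x'\}$. Ellipticity would then force $w=L_jG_jw$ to have order at least two. Thus $\ker\mathrm{ev}^j_x$ determines the interior point $x$, and $\mathrm{ev}^j_x=0$ exactly on the boundary.

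Call an isomorphism of structures between open subsets of the interiors a *matching* if it carries $G_1f$ to $G_2f$ for all $f\in C_c^\infty(O')$. By the last paragraph, the union of all matchings is a matching $\Phi:W_1\to W_2$. It is the identity on $O$. Let $W$ be the component of $W_1$ containing $O$. Unique continuation in the source variable gives $G_1=\Phi^*G_2$ on $W\times W$.

Suppose that $x_i\in W$ converge to an interior point $x_*\notin W$. We may assume $\Phi(x_i)\to y_*$. Since $\mathrm{ev}^1_{x_*}\ne0$ and $\Phi$ preserves lengths, $y_*$ is an interior point. Also $x_*\notin W_1$, and hence $y_*\notin W_2$.

For large $i$, take normal coordinate balls about $x_i$ and $\Phi(x_i)$ of a fixed small radius $R$, disjoint from $O'$, with frames related by $d\Phi$. Put $R_0=\operatorname{dist}(x_i,\partial W)<R$. In these coordinates $\Phi$ is the identity on $U$. By Theorem 3, the structures agree on a larger ball. By unique continuation, so do $G_1f$ and $G_2f$. That ball lies in $W$, which contradicts the choice of $R_0$.

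So $W$ is the whole interior, and by symmetry $\Phi$ is onto. It extends to the metric completions. The extension is smooth, because it preserves the distance to the boundary and the normal geodesics. It restricts to an isomorphism $M_1\to M_2$.

Finally, for $f\in C_c^\infty(\Gamma)$, the solutions $\Phi_*u^{(1)}_f$ and $u_f^{(2)}$ have the same Cauchy data on $\{b>0\}$, so they coincide. Thus $\Phi_*f=f$ for all such $f$, which forces $\Phi|_\Gamma=\mathrm{id}$. ∎

From now on we work in the setting of Theorem 3. Put
$$\theta=|x|-R_0,\qquad B_\tau=\{\theta<\tau\},\qquad q=\mathfrak s_2-\mathfrak s_1 .$$
By the Gauss lemma, $(g_2-g_1)(\partial_\theta,\cdot)=0$. Fix $0<\theta_0<R_0/2$ with $B_{3\theta_0}\Subset V$. Let $\mathcal S$ be the space of solutions of $L_1u=0$ on $B_{3\theta_0}$.

## 4. Rigidity of the Lamé system

### Constant coefficients

**Lemma 5.** *Let $\mathfrak s$ be constant and $\eta\in\mathbb C^n\setminus0$. Let $q_0=(h,\dot\lambda,\dot\mu)$ and the matrix differential operator $P(\partial)$ have constant complex coefficients. Suppose that $Le^{\eta\cdot x}P+\dot L_{e^{\eta\cdot x}q_0}=e^{\eta\cdot x}P'(\partial)L$ for some $P'$. Then there is a field $X=e^{\eta\cdot x}X_0$ such that $e^{\eta\cdot x}q_0=\mathcal L_X\mathfrak s$ and $e^{\eta\cdot x}P-\mathcal L_X$ is a left multiple of $L$.*

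*Proof.* Take $g=I$, and use the bilinear dot product. Put $\xi'=\xi+\eta$ and $\ell(\xi)=\mu\xi^2I+(\lambda+\mu)\xi\xi^T$. Applied to exponentials $e^{\xi\cdot x}$, the hypothesis reads
$$\ell(\xi')P(\xi)+\mathfrak b(\xi)=P'(\xi)\ell(\xi),\tag{8}$$
where $-\mathfrak b$ is the full symbol of $\dot L$. The part of $\mathfrak b$ of degree two in $\xi$ is
$$\mu\big(\xi^2h-h(\xi,\xi)I\big)+\hat\mu\,\xi^2I+(\hat\lambda+\hat\mu)\xi\xi^T .$$

Since $n\ge3$, the ring $\mathcal R=\mathbb C[\xi]/(\xi^2)$ is a graded domain, and $\xi^2$ restricts to a nonzero quadratic form on $\Pi=\{\eta\cdot\xi=0\}$. In $\mathcal R$ we have $\xi'^2=2\eta\cdot\xi+\eta^2$. Comparing top degrees gives the following test.

> $(*)$ If $\xi'^2$ divides in $\mathcal R$ a polynomial of degree at most $d$, then the restriction to $\Pi$ of its part of degree $d$ is divisible by $\xi^2|_\Pi$.

For an antisymmetric matrix $\Theta$, put $\mathbf a=\Theta\xi$ and $z=P(\xi)\mathbf a$. Then $\ell(\xi)\mathbf a=0$ in $\mathcal R^n$, so
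$$\mu\xi'^2z+(\lambda+\mu)(\xi'\cdot z)\xi'=-\mathfrak b\mathbf a\quad\text{in }\mathcal R^n.\tag{9}$$

*Step 1: reduction to a conformal variation.* By (9), $\xi'^2$ divides $\xi'\wedge\mathfrak b\mathbf a$. By $(*)$, $\xi^2$ divides $h(\xi,\xi)\,\xi\wedge\Theta\xi$ on $\Pi$. As $\Theta$ varies, the entries of $\xi\wedge\Theta\xi$ have no common zero except $0$. Since $\dim\Pi\ge2$, they have no common factor on $\Pi$. So $\xi^2$ divides $h(\xi,\xi)$ on $\Pi$, that is,
$$h=2\phi I+\eta\otimes X_0+X_0\otimes\eta .$$
By (4), we may subtract $\mathcal L_X$ and $\mathcal L_X\mathfrak s$, and assume $h=2\phi I$.

*Step 2: $\hat\mu=\phi=0$.* Formula (6) gives
$$\mathfrak b\mathbf a=\hat\mu(\eta\cdot\xi)\mathbf a+(\mathbf a\cdot\eta)(\hat\mu\xi+\beta\xi').$$
Choose $\Theta$ with $\Theta\eta\notin\mathbb C\eta$. Then the linear form $\mathbf a\cdot\eta$ is nonzero on $\Pi$. The dot product of (9) with $\xi'$ is
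$$(\lambda+2\mu)\xi'^2(\xi'\cdot z)=-(\mathbf a\cdot\eta)\big[(\hat\mu+\beta)\xi'^2-\hat\mu\eta^2\big].$$
By $(*)$, $\hat\mu\eta^2=0$. Cancel $\xi'^2$ and substitute the resulting value of $\xi'\cdot z$ into (9). Since $2\hat\mu\,\eta\cdot\xi=\hat\mu\xi'^2$, we find that $\xi'^2$ divides
$$(\mathbf a\cdot\eta)\big[(\hat\mu+\beta')\xi+\beta'\eta\big],\qquad\text{where }\ \beta'=\beta-\frac{\lambda+\mu}{\lambda+2\mu}(\hat\mu+\beta).$$
The components of $\xi$ have no common factor on $\Pi$, so $(*)$ gives $\hat\mu+\beta'=0$. A second application gives $\beta'=0$. Hence $\hat\mu=\beta=0$, so $h=0$ and $\dot\mu=0$.

*Step 3: $\dot\lambda=0$.* Now $\mathfrak b=\dot\lambda\,\xi'\xi^T$, and (8) becomes
$$P\ell(\xi)^{-1}+\frac{\dot\lambda\,\xi'\xi^T}{(\lambda+2\mu)^2\,\xi^2\,\xi'^2}=\ell(\xi')^{-1}P' .$$
The first term has poles only on $\xi^2=0$, and the last only on $\xi'^2=0$. These are distinct irreducible quadrics, so the poles are at most simple. Clearing denominators shows that $\xi'^2$ divides $\dot\lambda\,\xi'\xi^T$ in $\mathcal R$. By $(*)$, $\dot\lambda=0$. Then $P\ell^{-1}$ has no poles, so it is a polynomial. ∎

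### Variable coefficients

Write $L=L_1$. Call an operator $\sum P_\alpha\partial^\alpha$, or a jet $(\partial^\alpha u(y))$, *reduced* if only indices with $\alpha_n\le1$ occur. The coefficient of $\partial_n^2$ in $L$ is invertible. Thus every operator is congruent, modulo left multiples of $L$, to a reduced operator of no greater order. Likewise, the reduced jet of a formal power series solution is arbitrary, and its reduced $m$-jet determines its $m$-jet.

Every reduced $m$-jet at $y\in B_{3\theta_0}$ is attained in $\mathcal S$. Indeed, let $w=\sum_{\alpha_n\le1}c_\alpha\partial^\alpha\delta_y$ annihilate $\mathcal S$. Then $G_1w$ vanishes on $V\setminus\overline B_{3\theta_0}$, so it is supported at $y$. Hence $w=LG_1w$ annihilates all formal solutions, and $w=0$.

By compactness, for each $m$ there are finitely many $u_i\in\mathcal S$ and smooth row vectors $c_{i\alpha}$ on $\overline B_{\theta_0}$ such that, for all $u\in\mathcal S$,
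$$u^y:=\sum_i\sum_{|\alpha|\le m}\big(c_{i\alpha}(y)\partial^\alpha u(y)\big)u_i\quad\text{has the same $m$-jet at $y$ as }u.\tag{10}$$
This also holds for solutions $u$ defined only near $y$.

Fix $0<\tau\le\theta_0$. Call an ideal $\mathcal I\subset C^\infty(\overline B_\tau)$ of functions vanishing on $U$ *stable* if it is closed under differentiation and has the following property: whenever a smooth vector $z$ vanishes on $U$ and $\partial_\theta z-Az\in\mathcal I$ for a smooth matrix $A$, then $z\in\mathcal I$. Membership is understood componentwise.

**Proposition 6.** *Let $\mathcal I$ be stable. Let the differential operator $P$ and the variation $\mathfrak q=(h,\dot\lambda,\dot\mu)$ be smooth on $\overline B_\tau$ and vanish on $U$, with $h(\partial_\theta,\cdot)=0$. If $LPu+\dot L_{\mathfrak q}u\in\mathcal I$ for all $u\in\mathcal S$, then $\mathfrak q\in\mathcal I$ and $Pu\in\mathcal I$ for all $u\in\mathcal S$.*

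*Proof.* We may assume that $P$ is reduced. Let $nX^j$ be the trace of the coefficient of $\partial_j$ in $P$. Put $P^\circ=P-\mathcal L_X$ and $\mathfrak q^\circ=\mathfrak q-\mathcal L_X\mathfrak s_1$. Let $z=(z_A)$ list the entries of all $P^\circ_\alpha$, with weights $d_A=|\alpha|$, and the entries of $\mathfrak q^\circ$, with weights $d_A=0$.

Let $\mathcal E_B(z)$ list the following linear differential expressions:

- the entries of the coefficient of $\partial^{\alpha}$ in the reduced form of $LP^\circ+\dot L_{\mathfrak q^\circ}$, with weight $e_B=2-|\alpha|$;
- the traces of the first-order coefficients of $P^\circ$, with weight $e_B=-1$.

The former lie in $\mathcal I$, by (4) and because finitely many solutions span the reduced jets. The latter vanish.

The expression $\mathcal E_B$ has order at most $d_A+e_B$ in $z_A$. The terms of exactly this order are those obtained by freezing $\mathfrak s_1$ at the point $y$ in question. They form a symbol matrix $\mathfrak S(y,\eta)$ whose entries are homogeneous of degree $d_A+e_B$.

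This matrix is injective for every $\eta\in\mathbb C^n\setminus0$. Indeed, a reduced left multiple of $L$ is zero. So by Lemma 5, an element of the kernel corresponds to a pair $(\mathcal L_{X'},\mathcal L_{X'}\mathfrak s)$. The trace conditions give $X'=0$.

We now use the classical Nullstellensatz argument for systems of finite type (cf. [S]). The maximal minors of $\mathfrak S(y,\cdot)$ have no common zero except $0$. Their ideal therefore contains all monomials of large degree. By Cramer's rule and homogeneity, for large $D$ every $\eta^\alpha z_A$ with $|\alpha|=D+d_A$ is a combination of the $(\mathfrak Sz)_B$, with polynomial coefficients of degree $D-e_B$.

This says that a linear map between finite-dimensional spaces is surjective. It persists for nearby $y$ and for larger $D$. So one $D$ works on all of $\overline B_\tau$, with coefficients smooth in $y$.

Apply the corresponding differential operators to the $\mathcal E_B(z)$. Modulo $\mathcal I$, every $\partial^\alpha z_A$ with $|\alpha|=D+d_A$ is then a smooth linear combination of the entries of $\mathbf z=(\partial^\alpha z_A)_{|\alpha|<D+d_A}$. Stability gives $\mathbf z\in\mathcal I$.

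It remains to show that $X\in\mathcal I$. Put $\nu=\partial_\theta$. Since $h(\nu,\cdot)=0$,
$$(\mathcal L_Xg_1)(\nu,\cdot)=\nabla_\nu X^\flat+d\langle X,\nu\rangle-\langle X,\nabla\nu\rangle\in\mathcal I .$$
Evaluating on $\nu$ gives $\partial_\theta\langle X,\nu\rangle\in\mathcal I$, so $\langle X,\nu\rangle\in\mathcal I$. The displayed relation and stability then give $X\in\mathcal I$. ∎

## 5. The mixed Green kernel

A matrix function $K(x,y)$ is a *joint solution* if $L_1K=0$ and $L_2K=0$. Here $L_1$ acts on $x$ and the first index, and $L_2$ acts on $y$ and the second index. Joint solutions are smooth. They have unique continuation, because by (1) the function $J_xJ_yK$ solves a system with principal part $\Delta_{g_1}+\Delta_{g_2}$.

The hypotheses of Theorem 3 give a joint solution off the diagonal:
$$K=G_1\ \text{ on }V\times U,\qquad K=G_2\ \text{ on }U\times V .$$
Write $d$ for the $g_1$-distance and $\theta_+=\max(\theta,0)$.

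**Lemma 7.** *For some $\theta_1\in(0,\theta_0]$ and $C_0>1$, the kernel $K$ extends as a joint solution to*
$$\big\{(x,y)\in B_{\theta_1}\times B_{\theta_1}:\ d(x,y)>C_0\min(\theta_+(x),\theta_+(y))\big\}.$$

*Proof.* Let $z\in\partial U$ and $0<s<\theta_0/10$. Put $\Omega=B_{2\theta_0}\setminus\overline B(z,s)$ and $\Omega'=B_{\theta_0}\setminus\overline B(z,2s)$. Every $x\in\Omega'$ is joined to a ball in $U$ by a chain of boundedly many balls of radius comparable to $\min(|x-z|,\theta_0)$, whose fourfold enlargements lie in $\Omega$. By (3), there is $b>0$, independent of $z$ and $s$, such that $L_1$-solutions on $\Omega$ satisfy
$$\sup_{\Omega'}|v|\le C_s\big(e^{-j}\|v\|_{L^2(\Omega)}+e^{bj}\|v\|_{L^2(\Omega\cap U)}\big),\qquad j\ge0 .$$

Let $f\in C_c^\infty(\Omega')$ with $\|f\|_{L^1}\le1$. By Hahn–Banach, there are $f_j\in L^2(\Omega\cap U)$ of norm $O(e^{bj})$ such that $|\int(f-f_j)\cdot v|\le C_se^{-j}\|v\|_{L^2(\Omega)}$ for all such solutions $v$.

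The fields $G_2f_j$ are $L_2$-solutions of size $O(e^{bj})$ on $B(z,s/2)$. On $U\cap B(z,s/2)$ they equal $G_1f_j=G_1f+O(e^{-j})$. Apply (3) to $G_2(f_{j+1}-f_j)$, with center at depth $s/8$ below $z$ and radii $s/8$, $s/8+cs$, $s/4$. For small $c$, independent of $z$ and $s$, we can take $\vartheta>b(1-\vartheta)$. So $G_2f_j$ converges on $B(z,cs)$ to an $L_2$-solution that continues $G_1f|_U$.

This continuation is unique. Hence it is linear in $f$, bounded by $C_s\|f\|_{L^1}$, and zero for $f\in L_1C_c^\infty(\Omega')$. Its kernel is a joint solution on $\Omega'\times B(z,cs)$.

These extensions agree with each other by unique continuation in $y$. For small $\theta_1$ and large $C\ge2$, they cover $\{|x-y|>C\theta_+(y)\}$. Symmetrically, $K$ extends to $\{|x-y|>C\theta_+(x)\}$. Radial projection onto $\overline B_\tau$, with $\tau$ decreasing, joins each point of the overlap to $U\times U$ within the overlap. So the two extensions agree. ∎

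Take $\chi\in C_c^\infty(B_{\theta_1})$ equal to one on $B_{\theta_1/2}$. For $u\in\mathcal S$, define
$$\tilde u(y)=\int K(x,y)^TL_1(\chi u)(x)\,dx.\tag{11}$$
Then $\tilde u$ solves $L_2\tilde u=0$ on a fixed neighborhood of $\overline U$, and $\tilde u=u$ on $U$.

### A Hartogs lemma

Call a hypersurface $\{F=0\}$ *good* at $z_0=(x_0,y_0)$ if there are $\varphi_1(x)$ and $\varphi_2(y)$, admissible for $g_1$ at $x_0$ and for $g_2$ at $y_0$ respectively, such that $\varphi=\varphi_1+\varphi_2$ satisfies at $z_0$
$$\varphi=0,\qquad d\varphi=dF,\qquad\operatorname{Hess}(F-\varphi)>0\ \text{ on }\ker dF .$$
Goodness is invariant under conformal changes of the metrics. It is stable under small $C^2$ perturbations of $F$ and small $C^1$ perturbations of the metrics.

**Lemma 8.** *A joint solution $K$ defined on $\{F>0\}$ near a good point $z_0$ extends to a neighborhood of $z_0$.*

*Proof.* Work on a small product of balls. By (2), each $L_j$ has a left inverse $T^j_\tau$ on test fields. We extend it by orthogonal projection to a map from $H^1$ to $L^2$, uniformly bounded for the weight $e^{\tau\varphi_j}$. Operators acting in different variables commute.

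Let $\chi$ be a cutoff with small support, equal to one near $z_0$. On $\{F=0\}$ we have $\varphi\le-c|z-z_0|^2$. So there is $b>0$ such that $\varphi\le-b$ on $\operatorname{supp}d\chi\cap\{0\le F\le\epsilon\}$ for all small $\epsilon$.

Cut $K$ off to a smooth $K_0$ that vanishes for $F\le0$ and equals $K$ for $F\ge\epsilon$. Put $f_j=\chi L_jK_0$. Then $f_3=L_2f_1-L_1f_2$ is supported in $\{\varphi\le-b\}$.

The function $H_\tau=T^1_\tau f_1$ is compactly supported in $y$ and satisfies $L_2H_\tau=f_2+T^1_\tau f_3$. Therefore
$$H_\tau-T_\tau^2f_2=T^2_\tau T^1_\tau f_3,\qquad H_{\tau+1}-H_\tau=T^2_\tau(T^1_{\tau+1}-T^1_\tau)f_3 .$$
Both right sides are $O(e^{-b\tau})$ in $L^2$ with weight $e^{\tau\varphi}$. Thus $H_\tau$ and $T^2_\tau f_2$ converge, for integers $\tau\to\infty$, to a common limit $H$ on $\{\varphi>-b/2\}$. It satisfies $L_2H=f_2$ and, by symmetry, $L_1H=f_1$.

The bound on $T^1_\tau$ shows that $H=0$ where $\varphi>\max_{\operatorname{supp}f_1}\varphi$. This maximum is at most $o(1)$ as $\epsilon\to0$. So $K_0-H$ is a joint solution on a neighborhood of $z_0$ independent of $\epsilon$. For small $\epsilon$, it equals $K$ on a nonempty open subset of $\{F>0\}$ in that neighborhood. Unique continuation finishes the proof. ∎

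Our good hypersurfaces come from distance functions. Let $\rho(x,y)$ be the distance function of a metric. Let $\perp$ and $\parallel$ denote components perpendicular and parallel to the geodesic joining $x$ and $y$. Suppose that on the product
$$\operatorname{Hess}\rho\,\big((X,X'),(X,X')\big)\ge4b\,(|X^\perp|^2+|X'^\perp|^2),\qquad b>0.\tag{12}$$
Choose $\varphi_j$ with $d\varphi=d\rho$ and $\operatorname{Hess}\varphi_j(X,X)=2b|X^\perp|^2-b|X^\parallel|^2$ at the point. The traces in the definition of admissibility then equal $b$. So the level set of $\rho$ is good. It remains good if either metric is perturbed by much less than $\min(b,1)$ in $C^1$.

In hyperbolic space, (12) holds at all pairs $x\ne y$, by the second variation formula.

### Tubes

A *tube* over a thin open shell $Y$ around $\partial U$ is a relatively closed set $S\subset B_{\theta_1}\times Y$, bounded by a smooth hypersurface, whose fibers $S_y$ are small smoothly embedded balls containing $y$ in their interiors. We say that $K$ *extends outside $S$* if there is a joint solution on the complement of $S$ that equals $G_2(x,y)$ for $x$ near $0$.

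The extension is unique on each fiber, so this property is local in $y$. It always holds over $U$, with $K=G_1$. It also passes to limits in a continuous decreasing family of tubes.

If $K$ extends outside $S$ and $\partial S$ is good, then $K$ extends to a neighborhood of $\partial S$. Indeed, the extensions of Lemma 8, restricted to product neighborhoods in a collar of $\partial S$, agree by unique continuation. Over any compact part of $Y$, the kernel then extends outside all tubes sufficiently close to $S$.

**Lemma 9.** *For every $\epsilon>0$ there are arbitrarily small $a>0$ such that $K$ extends outside $\{d(x,y)\le\epsilon a\}$ over $\{-a/2<\theta<3a\}$.*

*Proof.* Put $A=2C_0^2$. Choose small positive numbers $A_0,\eta,a_0$, in this order. Define $a$ by $A(a/a_0)^\eta=A_0$. For small $\eta$ we have $3a<a_0$. For $a\le b\le a_0$, define $S^b$ over $\{-a/2<\theta<a_0\}$ by
$$d(x,y)^2\le A_b(y)\,(\theta(x)+b)(\theta(y)+b),\qquad A_b(y)=A\Big(\frac{\theta(y)+b}{a_0}\Big)^\eta\in[A_0/2,\,2A].$$

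Dilate about $y$ by the factor $(\theta(y)+b)^{-1}$, using a $g_1$-orthonormal frame. As $\eta,a_0\to0$, both metrics tend to the Euclidean metric, since they agree on $U$. The hypersurfaces $\partial S^b$ approach, uniformly in $C^2$, the hypersurfaces $|x-y|^2=A'x_ny_n$ with $A'\in[A_0/2,2A]$. These are level sets of the hyperbolic distance in a half-space. So for small $\eta$ and $a_0$, all $S^b$ are tubes with good boundary.

By Lemma 7, $K$ extends outside $S^{a_0}$, and it extends outside every $S^b$ over $\{\theta>a_0/2\}$. The tubes shrink as $b$ decreases. By the preceding discussion, the set of $b$ for which $K$ extends is open and closed, so it contains $a$. For $\theta(y)<3a$, points of $S^a$ satisfy $d\le C\sqrt{A_0}\,a\le\epsilon a$. ∎

## 6. Negatively curved metrics and the bootstrap hypothesis

The parameters are chosen in the order
$$k\ \text{(a large integer)},\qquad m=n+k+10,\qquad p=2n+k+m,\qquad\varepsilon,\qquad a,\qquad c .$$
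The last three are small, with $a\le\varepsilon/50$ and $c\le1/4$. The number $a$ comes from Lemma 9 with $\epsilon=\varepsilon/10$. A further parameter $\kappa\in(0,1]$ will tend to zero.

Constants $C$ and implicit constants are independent of $\varepsilon,a,c,\kappa$. Constants $C_a$ may depend on $\varepsilon$ and $a$, but not on $c$ or $\kappa$.

For $-a/4\le\theta\le4a$, define $s\in(0,4)$ and the radius $r$ by
$$s+(s/4)^\kappa=1+\theta/a-c,\qquad r=\varepsilon as^2.\tag{13}$$
Then $r$ increases with $\theta$ and decreases as $\kappa$ decreases. Moreover:
$$s\ge\theta/a-c;\qquad s\ge\tfrac35\ \text{ if }\kappa=1,\ \theta\ge0;\qquad\lim_{\kappa\to0}r=0\ \text{ if }\theta<ca.\tag{14}$$

Put
$$w=s+\kappa(s/4)^\kappa,\qquad\sigma=\varepsilon s,\qquad\gamma=\frac r{aw},\qquad\delta^2=\frac{r^2(s+w^2)}{a^2w^3}.$$
Since $s\le w\le5$, these definitions give
$$r,\gamma\le\sigma\le4\varepsilon,\qquad r/a\lesssim\delta\lesssim\gamma,\qquad\gamma^3\le\sigma\delta^2,\qquad\sigma^5\lesssim\delta^2.\tag{15}$$

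Let $\psi=-\log r$. From (13) we have $d\theta/d\log s=aw$ and $(s/4)^\kappa\ge1/10$. Hence
$$\psi'=-\frac2{aw},\qquad\psi''=\frac{2\big(s+\kappa^2(s/4)^\kappa\big)}{a^2w^3}\asymp\frac{\delta^2}{r^2},\qquad|\psi^{(j)}|\lesssim(aw)^{-j}.$$
In particular, $\psi'^2\ge\psi''\gtrsim|\psi'|/a$.

Define $\hat g_j=r^{-2}g_j$. The sectional curvature of $\hat g_1$ on a two-plane $\Pi$ is
$$r^2\big[\operatorname{Sec}_{g_1}(\Pi)-\operatorname{tr}_\Pi\operatorname{Hess}\psi-|d\psi|^2+|d\psi|_\Pi^2\big]=-r^2\big[\psi''|d\theta|_\Pi^2+\psi'^2(1-|d\theta|_\Pi^2)+O(|\psi'|)\big].$$
For small $a$ it follows that, with norms taken in $\hat g_1$,
$$\operatorname{Sec}\le-\delta^2/C,\qquad|\mathrm{Rm}|\lesssim\gamma^2,\qquad|\nabla\mathrm{Rm}|\lesssim\gamma^3.\tag{16}$$

Let $Y=\{-a/8<\theta<3a\}$. Let $\rho(x,y)$ be the $\hat g_1$-distance, and put $\rho_*(y)=\sigma(y)^{-1/2}$.

For $y\in Y$, the quantities $s,w,r,\delta$ are comparable to their values at $y$ on the $g_1$-ball of radius $aw(y)/100$. On that ball, $\gamma(y)^2\hat g_1$ is uniformly elliptic with uniformly bounded derivatives in the coordinates $(x-y)/(aw(y))$. Also $\rho_*\gamma\le\sigma^{1/2}$. So on $\{0<\rho\le3\rho_*\}$ the distance is smooth, and
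$$\rho=\big(1+O(\varepsilon^{1/2})\big)\,d(x,y)/r(y).$$
Unless an argument is shown, $r,\sigma,\gamma,\delta$ are evaluated at $y$ from now on.

On this region, for the product metric $\hat g_1\oplus\hat g_1$, we have
$$\operatorname{Hess}\rho\,\big((X,X'),(X,X')\big)\gtrsim\delta^2\rho\,(|X^\perp|^2+|X'^\perp|^2),\qquad|\operatorname{Hess}\rho|\lesssim\rho^{-1},\tag{17}$$
$$|\Delta_x\rho-\Delta_y\rho|\lesssim\varepsilon^{1/2}\delta^2\rho.\tag{18}$$
Indeed, the Hessian is the index form of the normal Jacobi field with end values $X^\perp,X'^\perp$. In a parallel frame, this field differs from the linear interpolation by a relative error $O(\rho^2\gamma^2)$. With (16), this gives (17). It also gives
$$\Delta_x\rho=\frac{n-1}\rho-\int_0^\rho(t/\rho)^2\operatorname{Ric}(t)\,dt+O(\rho^3\gamma^4),$$
where $\operatorname{Ric}(t)$ is the Ricci curvature in the direction of the geodesic at distance $t$ from $y$. The formula for $\Delta_y\rho$ has $1-t/\rho$ in place of $t/\rho$. The constant part of $\operatorname{Ric}(t)$ cancels in the difference, which is therefore $O(\rho^2\gamma^3)$. By (15), this proves (18).

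Let $S_\kappa$ be the tube $\{\rho\le1\}$ over $Y$. It shrinks continuously as $\kappa$ decreases. Take the solutions $u_i$ from (10) for the order $m$, and put
$$Q=\big(q,\ (\tilde u_i-u_i)_i\big).$$
This is a fixed smooth function near $\overline U$, and it vanishes on $U$.

> **Hypothesis $H(c,\kappa)$.** The kernel $K$ extends outside $S_\kappa$, and $|Q|\le r^p$ for $0\le\theta\le4a$.

Assume this hypothesis. Since $r$ is increasing, $\sup_{B_\tau}|Q|\le r(\tau)^p$. Interpolating on $B_\tau$ with the fixed higher norms of $Q$ gives
$$|\partial^\alpha Q|\le C_\alpha r^{p-1}.\tag{19}$$
For small $a$, the tensor $\hat g_2-\hat g_1$ and its first covariant derivative therefore have $\hat g_1$-norm at most $r^3\ll\delta^2$. By (17) and (12), $\partial S_\kappa$ is good. Hence *$K$ extends to a neighborhood of $\partial S_\kappa$*. In particular, it is smooth on $\{\rho\ge1\}$.

## 7. A uniform bound

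Throughout this section we assume $H(c,\kappa)$. On the product, gradients, norms and integrals refer to $\hat g_1\oplus\hat g_1$, and integrals are taken over $\{\rho>1\}$.

Introduce the indefinite inverse metric, vector field and ultrahyperbolic operator
$$\mathbf h=\hat g_1^{-1}\oplus\big(-|d_y\rho|_{\hat g_2}^{-2}\,\hat g_2^{-1}\big),\qquad N=\mathbf h\,d\rho,\qquad Dv=\operatorname{div}(\mathbf h\,dv).$$
By construction, $N\rho=0$. On $\{1\le\rho\le3\rho_*\}$, the tensor $\mathbf h$ differs by $O(r^3)$ in $C^1$ from the parallel tensor $\hat g_1^{-1}\oplus(-\hat g_1^{-1})$.

**Lemma 10.** *Let $f=(\rho-1)^k$, with $k$ large and $\varepsilon$ small. Let $v$ be real and smooth on $\{\rho\ge1\}$, with support in $\{\rho\le2\rho_*\}$ over a compact subset of $Y$. Then*
$$\int\delta^2\rho f\big(|\nabla v|^2+\rho^{-2}v^2\big)\le C\int\rho f\big(k^{-1}|Dv|^2+\varepsilon|\Delta_xv|^2\big),$$
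*where $C$ is independent of $k$ and $p$.*

*Proof.* Multiply $Dv$ by $fNv$ and integrate by parts. There are no boundary terms, and $Nf=0$. Thus
$$-\int f\,Nv\,Dv=\int\Big[f'(Nv)^2+f\operatorname{Hess}\rho(\mathbf h\,dv,\mathbf h\,dv)-\tfrac12f(\operatorname{div}N)\,\mathbf h(dv,dv)+O(r^3)f|\nabla v|^2\Big].$$
Here $\operatorname{div}N=\Delta_x\rho-\Delta_y\rho+O(r^3)$. We use (17), (18), Cauchy's inequality, and the bounds $f'\ge kf/\rho$ and $\delta^2\rho^2\lesssim\varepsilon$. The result is
$$\int\delta^2\rho f\big(|\nabla_x^\perp v|^2+|\nabla_y^\perp v|^2+(Nv)^2\big)\lesssim\frac1k\int\rho f|Dv|^2+\varepsilon^{1/2}\int\delta^2\rho f|\nabla v|^2.\tag{20}$$

The only derivative missing on the left is $v_\rho=\langle\nabla_x\rho,\nabla_xv\rangle$. Fix $y$, and put $F=\rho(\rho-1)^{k+1}/(k+1)$. Then $\rho f\le F'\le2\rho f$ and $F\le\rho^2f/k$. Multiplying $\Delta_xv$ by $Fv_\rho$ and integrating in $x$ gives
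$$\tfrac12\int F'\big(v_\rho^2-|\nabla^\perp_xv|^2\big)\le\int F|v_\rho||\Delta_xv|+C\int\frac F\rho|\nabla_xv|^2 .$$
For large $k$, it follows that
$$\int\rho fv_\rho^2\lesssim\int\rho f\big(|\nabla_x^\perp v|^2+\rho^2|\Delta_xv|^2\big).$$
Also $\operatorname{div}_x(f\nabla_x\rho)\ge f/\rho$, which gives the Hardy inequality $\int fv^2/\rho\le4\int\rho fv_\rho^2$.

Multiply these two inequalities by $\delta^2$, integrate in $y$, and combine them with (20). The last term of (20) is absorbed for small $\varepsilon$. ∎

Put $W=K-G_1$, which vanishes for $y\in U$. Using the present value of $a$ in $J$, define
$$Z=\big(r(x)r(y)\big)^{(n-2)/2}J_xJ_yW,\qquad\mathfrak m(y)^2=\int_{2\le\rho\le3}\big(|Z|^2+|\nabla Z|^2\big)\,dV_{\hat g_1}(x).$$

We have $L_1W=0$ in $x$, and $L_2W=(L_1-L_2)G_1$ with all three operators acting in $y$. Conformal covariance gives
$$\Delta_{\hat g_j}\big(r^{(n-2)/2}v\big)=r^{(n+2)/2}\big(\Delta_{g_j}v+O((aw)^{-2})v\big).$$
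By (1), the resulting equations for $Z$ have first-order coefficients $O(r/a)$ and zeroth-order coefficients $O(\sigma r/a+\gamma^2)$. By (19) and the bounds on $G_1$, their source is $O(r^{p-3})$. Using (15) and $\sigma\lesssim\rho^{-1}$, we get
$$|DZ|+|\Delta_xZ|\le C\delta\big(|\nabla Z|+\rho^{-1}|Z|\big)+O(r^{p-3}),\qquad 1\le\rho\le2\rho_*,\tag{21}$$
with $C$ independent of $k$ and $p$.

The next lemma controls the error caused by cutting off at $\rho\sim\rho_*$.

**Lemma 11.** *For $\rho_*\le\rho\le2\rho_*$,*
$$|Z|+|\nabla Z|\lesssim\sigma^{-2}\rho_*^{-m}\,\mathfrak m(y)+r^{p-n-m}.$$

*Proof.* Fix $y$. Choose a cutoff $\chi$ in the first variable, equal to one on $\{\rho\le2\}$ and supported in $\{\rho<3\}$, with $|\partial^\alpha\chi|\lesssim r^{-|\alpha|}$. For an $L_1$-solution $\omega$ outside the fiber of $S_\kappa$ and an $L_1$-solution $v$ near $\{\rho\le3\}$, put
$$[\omega,v]=\int\omega\cdot L_1(\chi v)\,dx .$$
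Any other cutoff equal to one near the fiber gives the same value. If $\operatorname{av}$ denotes the average over $\{2\le\rho\le3\}$, then
$$|[\omega,v]|\lesssim r^{n-2}\operatorname{av}|\omega|\ \sup_{\rho\le3}\big(|v|+r|\partial v|\big).\tag{22}$$

Taking columns, we have
$$[W(\cdot,y),u]=(\tilde u-u)(y)\quad(u\in\mathcal S),\qquad[W(\cdot,y),G_1(\cdot,x)]=W(x,y)^T.\tag{23}$$
The first identity follows from (11). In the second, with a cutoff vanishing near $x$, both sides are joint solutions on the connected complement of $S_\kappa$. Both vanish for $y\in U$ *after* their common term $-G_1(x,y)^T$ is included, so we compare them without that term. Precisely, $[K(\cdot,y),G_1(\cdot,x)]$ and $K(x,y)^T$ are the joint solutions in question. They agree for $y\in U$, hence everywhere. Subtracting $[G_1(\cdot,y),G_1(\cdot,x)]=G_1(x,y)^T$ gives the identity.

The components of $Z$ and $\nabla_yZ$ are components of expressions $(r(x)/r(y))^{(n-2)/2}J_x\omega$. Here $\omega$ is a combination, with bounded coefficients, of the columns of $\partial_y^{\alpha'}W(\cdot,y)$ for $|\alpha'|\le2$. For such $\omega$, the definition of $\mathfrak m$, (19) and the $y$-derivatives of (23) give
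$$\operatorname{av}|\omega|\lesssim\mathfrak m(y),\qquad|[\omega,u_i]|\lesssim r^{p-1},\qquad\omega(x)^T=[\omega,G_1(\cdot,x)].$$

Let $v$ be a column of $r^{|\alpha|}\partial_x^\alpha G_1(\cdot,x)$, where $|\alpha|\le2$ and $d(x,y)\asymp\rho_*r$. Write $v=v^y+(v-v^y)$ as in (10). By the bounds on $G_1$, the coefficients of the $u_i$ in $v^y$ are $O(r^{2-n-m})$. By Taylor's theorem, the supremum in (22) for $v-v^y$ is $O(r^{2-n}\rho_*^{-m})$. Hence
$$r^{|\alpha|}|\partial^\alpha\omega(x)|\lesssim\rho_*^{-m}\mathfrak m(y)+r^{p+1-n-m}.$$
Applying $J_x$ costs a factor $a/r\le\min(\sigma^{-2},r^{-1})$. ∎

**Proposition 12.** *With the parameters chosen as in §6, the hypothesis $H(c,\kappa)$ implies*
$$\int_{0<\theta<2a}\mathfrak m(y)^2\,dy\le C_a .$$

*Proof.* Let $\chi=\chi_0(\rho/\rho_*)\chi_1(\theta(y))$. Here $\chi_0=1$ on $[0,1]$ and $\chi_0=0$ on $[2,\infty)$, while $\chi_1=1$ on $[0,2a]$ and $\operatorname{supp}\chi_1\subset(-a/8,5a/2)$. The first two derivatives of $\chi$ are bounded. Put
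$$\mathcal N=\int\chi^2\delta^2\rho f\big(|\nabla Z|^2+\rho^{-2}|Z|^2\big)<\infty .$$

Apply Lemma 10 to the components of $\chi Z$, and use (21):
$$\mathcal N\le C(k^{-1}+\varepsilon)\mathcal N+C\int_{\operatorname{supp}d\chi}\rho f\big(|Z|^2+|\nabla Z|^2\big)+C_a .$$
We bounded the source term using
$$\int\rho_*^{\,n+k+1}\,r^{2(p-n-m)}\,r^{-n}\,dy\le C,\tag{24}$$
which follows from $\rho_*\le r^{-1/2}$ and the choice of $p$. Now fix $k$ so large, and $\varepsilon$ so small, that the first term on the right is at most $\mathcal N/4$.

The remaining integral splits into three parts.

- For $\theta(y)<0$, we have $Z=0$.
- For $2a\le\theta(y)\le5a/2$, we have $s\ge1$. The integration then takes place in a fixed compact subset of the domain given by Lemma 9. This part is at most $C_a$.
- For $0\le\theta(y)\le2a$, only $\rho_*\le\rho\le2\rho_*$ contributes, and we use Lemma 11. By the choice of $m$ and (15),
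$$\rho_*^{\,n+k+1}\sigma^{-4}\rho_*^{-2m}\le\sigma^6\lesssim\varepsilon\delta^2 .$$
So by (24), this part is at most $C\varepsilon\int\delta^2\mathfrak m^2\,dV_{\hat g_1}(y)+C\le C\varepsilon\mathcal N+C$.

For small $\varepsilon$ we conclude that $\mathcal N\le C_a$. The proposition follows, because $\delta^2\,dV_{\hat g_1}\gtrsim dy$. ∎

## 8. Proof of Theorem 3

The function $Q$ vanishes to infinite order on $\partial U$. When fixing $a$, we may therefore also require
$$|Q|\le\tfrac12\theta^{2p}\qquad\text{for }0\le\theta\le4a.\tag{25}$$
All parameters except $c$ and $\kappa$ are now fixed.

**Improving the bound.** For $b>0$, let $\mathcal O(b)$ be the set of functions $z\in C^\infty(\overline B_{2a})$ that vanish on $U$ and satisfy, for all $j$ and all $b'<b$,
$$\|z\|_{C^j(B_\tau)}\le C_{z,j,b'}\,r(\tau)^{b'},\qquad 0\le\tau\le2a,$$
uniformly over all pairs $(c,\kappa)$ for which $H(c,\kappa)$ holds.

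By interpolation on the balls $B_\tau$, it suffices to check this bound in $L^2(B_\tau)$ or in $C^0(B_\tau)$. By Gronwall's inequality along rays, $\mathcal O(b)$ is a stable ideal. Also $\mathcal O(p)\mathcal O(p)\subset\mathcal O(2p)$, and $q\in\mathcal O(p)$.

Use (10) with the order $2p$ in place of $m$, and denote the solutions and coefficients by $u_i'$ and $c'_{i\alpha}$. Define
$$Pu=\sum_i\sum_{|\alpha|\le2p}\big(c'_{i\alpha}\partial^\alpha u\big)(\tilde u_i'-u_i').$$
This differential operator has smooth coefficients that vanish on $U$, and it does not depend on $c$ or $\kappa$. For $u\in\mathcal S$, (23) gives
$$(\tilde u-u-Pu)(y)=[W(\cdot,y),\,u-u^y].$$
By (22) and Taylor's theorem, the right side is at most $C_u\,r^{2p+1}\mathfrak m(y)$ in absolute value. Proposition 12 therefore gives
$$\tilde u-u-Pu\in\mathcal O(2p).\tag{26}$$

Since $L_1u=0$ and $L_2\tilde u=0$, it follows that
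$$L_1Pu+(L_2-L_1)\tilde u\in\mathcal O(2p).\tag{27}$$
In particular, $L_1Pu\in\mathcal O(p)$. Proposition 6, applied with $\mathfrak q=0$, gives $Pu\in\mathcal O(p)$. Hence $\tilde u-u\in\mathcal O(p)$ for every $u\in\mathcal S$.

The coefficients of $L_2-L_1-\dot L_q$ are at least quadratic in $q$ and its derivatives. So (27) now gives
$$L_1Pu+\dot L_qu\in\mathcal O(2p).$$
Apply Proposition 6 again, with $\mathfrak q=q$. Together with (26), it gives $Q\in\mathcal O(2p)$. Thus there is a constant $C_*$, independent of $c$ and $\kappa$, such that
$$H(c,\kappa)\ \Longrightarrow\ |Q|\le C_*r^{p+1}\quad\text{for }0\le\theta\le2a.\tag{28}$$

**The continuity argument.** Fix $0<c\le1/4$ with $C_*(2ca)^2\le1/2$. We claim that $H(c,\kappa)$ holds for all $\kappa\in(0,1]$.

For $\kappa=1$, (14) gives $r\ge\frac9{25}\varepsilon a\ge\theta^2$ on $0\le\theta\le4a$. So $H(c,1)$ follows from Lemma 9 and (25).

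The hypothesis passes to positive limits of decreasing sequences of $\kappa$. It remains to show that it persists when $\kappa$ is decreased slightly.

Assume $H(c,\kappa)$. Where $r\ge\theta^2$, (25) gives $|Q|\le\frac12r^p$. This covers $\theta\ge2ca$, because there $s\ge\theta/(2a)$ and so $r\ge\varepsilon\theta^2/(4a)\ge\theta^2$. At all remaining points, $r<\theta^2<(2ca)^2$, and (28) gives $|Q|\le\frac12r^p$. So the bound on $Q$ persists for nearby $\kappa$.

By the end of §6, $K$ extends across $\partial S_\kappa$. It therefore extends outside nearby tubes over a neighborhood of $\{0\le\theta\le2a\}$. Over $U$ it always extends, and over $\{a<\theta<3a\}$ it does so by Lemma 9 and (14). This proves the claim.

Finally, let $\kappa\to0$. By (14), $r\to0$ for $\theta<ca$. Hence $q=0$ on $B_{ca}$. This proves Theorem 3, and with it Theorem 1. ∎
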